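\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Brakke regularity for parabolic Allen--Cahn systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parabolic Allen--Cahn \textit{system}
\[
\partial_tu=\Delta u-\eps^{-2}\nabla W(u),\qquad u(x,t)\in\R^N,
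\]
is the standard diffuse model of multiphase mean curvature flow. We prove a Brakke-type regularity theorem for it in every dimension, for multi-well potentials with non-degenerate minimal connections and a strict triangle inequality. Suppose that a solution is weakly close to a flat interface of multiplicity one and that its discrepancy satisfies a scale-invariant upper bound. Then the interface is a graph with a parabolic $C^{2,\alpha}$ estimate uniform in $\eps$ and in time, its normal velocity and mean curvature satisfy $|v+H|\lesssim\eps$, and the solution is a one-dimensional profile up to $O(\eps^2)$. The discrepancy bound is necessary for systems and automatic for the scalar equation. We assume no minimality, stability or curvature bound, and use neither a comparison principle for the system nor a monotonicity formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

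The Allen--Cahn system $\eps^2\Delta u=\nabla W(u)$ is the Euler--Lagrange equation of the energy
\[
\int e\,dx,\qquad e:=\frac{\eps}{2}|\nabla u|^2+\frac{W(u)}{\eps},
\]
where $W:\R^N\to[0,\infty)$ vanishes on a finite set $Z$ of wells. Each well represents a phase. As $\eps\to0$, the energy converges to a weighted area of the interfaces between the phases \cite{Bal90}. We study its gradient flow
\begin{equation}\label{eq:AC}
\partial_tu=\Delta u-\frac{\nabla W(u)}{\eps^2},
\end{equation}
whose interfaces are expected to move by mean curvature.

\subsection{The scalar equation and mean curvature flow}

For $N=1$, Ilmanen \cite{Ilm93} proved that solutions of \eqref{eq:AC} converge to a Brakke flow. By Brakke's regularity theorem \cite{Bra78,KT14}, such a flow is smooth wherever it is weakly close to a hyperplane of multiplicity one. One would like the same statement before passing to the limit, with estimates independent of $\eps$.

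For stationary solutions, this theory was developed by Caffarelli and C\'ordoba \cite{CC06}, Savin \cite{Sav09}, Wang \cite{Wan17}, and Wang and Wei \cite{WW19}. Nguyen and Wang \cite{NW20,NW24} proved a Brakke-type theorem for the scalar flow. As explained by An-Lacroix and Tashiro \cite{AT25}, their second-order estimate is obtained on time intervals that depend on $\eps$.

For the free boundary Allen--Cahn equation, \cite{AT25} establishes a $C^{2,\alpha}$ estimate uniform in time, together with $|v+H|\lesssim\eps$. The hypotheses there are bounds on curvature and velocity, and a scale-invariant bound on the discrepancy. That paper asks for a Brakke-type theorem for Allen--Cahn equations in full generality.

\subsection{Parabolic Allen--Cahn systems}

The scalar theory rests on the comparison principle and on the sign of the \textit{discrepancy}
\[
\xi:=\frac{\eps}{2}|\nabla u|^2-\frac{W(u)}{\eps}.
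\]
Modica's inequality $\xi\le0$ is what gives Ilmanen's monotonicity formula. For $N\ge2$ there is no comparison principle in general, and Modica's inequality can fail \cite{Smy14}.

Accordingly, much less is known for systems. Convergence to multiphase mean curvature flow holds if the energies converge \cite{LS18}, and for special potentials \cite{FM24,LT26}. For general potentials in the plane, Bethuel \cite{Bet25} and Dai, Fu, Wang and Wang \cite{DFWW26} proved clearing-out and rectifiability of the limit interface.

Systems also have a new kind of singularity. An interface can be geometrically flat and still carry structure of size $\eps$ in its tangential directions. Examples are the double layers of \cite{ABG97,Sch02} and the pseudo-profiles of \cite{Bet25,BLO26}. We show that a one-sided bound on the discrepancy excludes all such structure, and that Brakke's theorem then holds.

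\subsection{Main results}

Let $d_W$ be the distance on $\R^N$ with length element $\sqrt{2W(z)}\,|dz|$. Fix two distinct wells $a,b$ and set $\sigma:=d_W(a,b)$. A \textit{minimal connection} is a map $q:\R\to\R^N$ with
\[
q(-\infty)=a,\qquad q(+\infty)=b,\qquad J(q):=\int_\R\Big(\frac12|q'|^2+W(q)\Big)\,ds=\sigma.
\]
We assume throughout that $W\ge0$ is smooth and satisfies the following.
\begin{itemize}
\item[(W1)] $Z=\{W=0\}$ is finite, $\nabla^2W>0$ on $Z$, and $\liminf_{|z|\to\infty}W(z)>0$.
\item[(W2)] $\sigma<d_W(a,z)+d_W(z,b)$ for every $z\in Z\setminus\{a,b\}$.
\item[(W3)] For every minimal connection $q$, the $L^2$ kernel of $\cL:=-\partial_s^2+\nabla^2W(q)$ is spanned by $q'$.
\end{itemize}
Condition (W2) prevents a third phase from wetting the interface. Condition (W3) is generic \cite{Sch02}. All three hold for scalar double-well potentials with non-degenerate wells, and for the triple-well potential $|z^3-1|^2$ on $\mathbb C$ (see \cite{JS21} for (W3)). The minimal connection need not be unique.

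Write $x=(y,s)\in\R^{n-1}\times\R$, and let
\[
Q_r:=B_r^n\times(-r^2,0],\qquad P_r:=B_r^{n-1}\times(-r^2,0].
\]
Let $u_*$ equal $a$ for $s<0$ and $b$ for $s>0$. Fix $\lambda>0$ such that the closed balls $\overline B_{2\lambda}(z)$, $z\in Z$, are disjoint and $W$ is uniformly convex on each. The \textit{diffuse interface} is $\cI:=\{\dist(u,Z)\ge\lambda\}$. All H\"older norms are parabolic.

\begin{theorem}[Brakke regularity]\label{thm:main}
Let $n\ge2$, $\alpha\in(0,1)$ and $M>0$. There are constants $\delta_0>0$ and $C$, depending only on $n,\alpha,M,W$, such that the following holds. Let $\eps\le\delta_0$, let $u$ solve \eqref{eq:AC} in $Q_1$ with $|u|\le M$, and assume:
\begin{itemize}
\item[(i)] \textit{Discrepancy bound.}
\[
\eps\xi\le\delta_0\quad\text{in }Q_{7/8}.
\]
\item[(ii)] \textit{Flatness and multiplicity one.}
\[
\iint_{Q_1}|u-u_*|\le\delta_0,\qquad \iint_{Q_1}e\le\sigma|B_1^{n-1}|+\delta_0.
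\]
\end{itemize}
Then there are a minimal connection $q$ and graphs $\Gamma_t=\{s=g(y,t)\}$ with
\begin{equation}\label{eq:main1}
\|g\|_{C^{2,\alpha}(P_{5/8})}\le C.
\end{equation}
Their normal velocity $v$ and mean curvature $H$ satisfy
\begin{equation}\label{eq:main2}
\|v+H\|_{L^\infty(P_{1/2})}+\eps^\alpha[v+H]_{C^\alpha(P_{1/2})}\le C\eps.
\end{equation}
If $d_\Gamma(\cdot,t)$ is the signed distance to $\Gamma_t$, positive above it, then
\begin{equation}\label{eq:main3}
\|u-q(d_\Gamma/\eps)\|_{L^\infty(Q_{1/2})}+\eps^{2+\alpha}[u-q(d_\Gamma/\eps)]_{C^{2,\alpha}(Q_{1/2})}\le C\eps^2.
\end{equation}
\end{theorem}

To our knowledge, this is new for $N\ge2$ even when $u$ is stationary. Hypothesis (i) allows $\xi$ to be positive and of the same order $1/\eps$ as the energy density, so it does not restore the monotonicity formula.

We give three consequences, decreasing $\delta_0$ if necessary. The first extends the rigidity theorem of \cite{Wan17} to ancient solutions of systems.

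\begin{corollary}[Liouville theorem]\label{cor:liouville}
Let $u$ solve \eqref{eq:AC} with $\eps=1$ in $\R^n\times(-\infty,0]$, with $|u|\le M$ and $\xi\le\delta_0$. Suppose that the rescalings $u(R_jx,R_j^2t)$ satisfy \textup{(ii)} for some sequence $R_j\to\infty$. Then $u(x,t)=q(x\cdot\nu)$ for a minimal connection $q$ and a unit vector $\nu$.
\end{corollary}

The second shows that (i) propagates in time as long as the flow stays geometrically regular. Here $t_0$ may be of order $\eps^2$.

\begin{corollary}[Persistence]\label{cor:persist}
Let $u$ solve \eqref{eq:AC} in $\R^n\times(0,T]$ with $|u|\le M$, and let $\eps\xi\le\delta_0$ for $t\le t_0$. Suppose that, for each $t\in[t_0,T]$, $\R^n$ is covered by balls $B_{r/2}(x)$ with $\eps/\delta_0\le r\le\sqrt t$ such that $Q_r(x,t)$ either misses $\cI$ or satisfies \textup{(ii)} after a rigid motion and rescaling. Then $\eps\xi\le\delta_0$ up to time $T$, and Theorem~\ref{thm:main} applies in every cylinder of the second kind.
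\end{corollary}

The third concerns the setting of \cite{LS18}.

\begin{corollary}[Almost everywhere regular convergence]\label{cor:ae}
Assume \textup{(W2)} and \textup{(W3)} for every pair of wells. Let $u_\eps$ solve \eqref{eq:AC} in an open subset of $\R^n\times\R$, with $|u_\eps|\le M$ and $\eps\xi\le\delta_0$. Suppose that $u_\eps$ converges in $L^1_{\rm loc}$ to a $Z$-valued map $u_0$ with interfaces $\Sigma_{zz'}(t)$, and that
\[
e\,dx\,dt\rightharpoonup\mu_0:=\sum_{\{z,z'\}}d_W(z,z')\,\mathcal H^{n-1}\llcorner\Sigma_{zz'}(t)\,dt
\]
as Radon measures. Then $\mu_0$-almost every point has a neighborhood in which the limit interface is a smooth mean curvature flow. There the graphs given by Theorem~\ref{thm:main} converge to it in $C^{2,\alpha'}$ for every $\alpha'<\alpha$.
\end{corollary}

\begin{remark}[Necessity of the discrepancy bound]\label{rmk:nec}
Since $|q'|^2=2W(q)$, estimate \eqref{eq:main3} gives $|\eps\xi|\le C\eps^2$ in $Q_{1/2}$. Thus, under (ii), hypothesis (i) is equivalent to the conclusion up to shrinking the cylinder.

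It does not follow from (ii). Consider a two-well potential, radially nondecreasing at infinity, with exactly two minimal connections $q_\pm$ up to translation, both non-degenerate. Schatzman \cite{Sch02} (see also \cite{Fus16}) constructed a stationary solution on $\R^2$ which converges exponentially to the wells as $s\to\pm\infty$ and to translates of $q_\pm$ as $y\to\pm\infty$. Its rescalings satisfy (ii) for small $\eps$ but violate \eqref{eq:main3}.
\end{remark}

\begin{remark}[The scalar equation]\label{rmk:scalar}
For $N=1$, every bounded solution in $\R^n\times(-\infty,0]$ satisfies $\xi\le0$ \cite{BG15}. By compactness at scale $\eps$, hypothesis (i) is then automatic for small $\eps$. Moreover, \eqref{eq:main3} bounds $\eps q^{-1}(u)$ in $C^{2,\alpha}$ wherever $u$ lies in a fixed compact subinterval of $(a,b)$. This gives the estimates of \cite{AT25} for the classical Allen--Cahn equation, with (ii) in place of the curvature bound.
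\end{remark}

\begin{remark}[Scope]
Theorem~\ref{thm:main} makes no assertion near junctions or at higher multiplicity. It also does not cover the discontinuous potential of \cite{AT25}.
\end{remark}

The proof is an excess decay argument. The excess is the relative entropy of Fischer, Laux and Simon \cite{FLS20} with respect to a static hyperplane. It controls the energy as well as the tilt, so its decay supplies the upper density bounds usually obtained from monotonicity. For the lower density bound we estimate the entropy of the energy density along the heat flow. This method was used by De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR26} for the anisotropic Michael--Simon inequality. See \cite{DFT26} for Allard regularity of anisotropic varifolds.

The central step is the Caccioppoli inequality of Proposition~\ref{prop:cacc}. As in \cite{Wan17,DHP24}, we compare slices of $u$ with the model profile. We then use an inner variation which stretches the bad slices and translates the layer rigidly on the good ones. On the bad slices, (i) makes the vertical stress almost nonnegative. On the good slices, (W3) controls it. The remaining error is $e^{-\sqrt{r/\eps}}$ at scale $r$, instead of the usual $(\eps/r)^2$. The excess therefore decays down to the scale $\eps|\log\eps|^3$, and Schauder theory applies directly to the interface.

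Section~\ref{sec:prelim} collects preliminary facts. Section~\ref{sec:density} proves the lower density bound, and Section~\ref{sec:excess} proves the excess decay. Section~\ref{sec:second} contains the proofs of Theorem~\ref{thm:main} and its corollaries.

\begin{center}
\begin{tabular}{p{2.6cm}p{11cm}}
\multicolumn{2}{c}{\textbf{Notation}}\\[0.5em]
$|X|$ & $|x|+|t|^{1/2}$ for a space-time point $X=(x,t)$\\
$Q_r(X)$, $P_r(Y)$ & translates of $Q_r$ and $P_r$\\
$\nabla'$, $\Box$ & $\nabla_y$ and $\partial_t-\Delta_y$\\
$\ip{\cdot}{\cdot}$, $\|\cdot\|$ & inner product and norm of $L^2(\R,ds)$\\
$T$ & the stress tensor $eI-\nabla u^T\nabla u$ (for $\eps=1$)\\
$\psi$ & the calibration of Lemma~\ref{lem:calib}\\
$\fe_\nu$, $E(R,\nu)$ & excess density and excess, see \eqref{eq:excess}\\
$\bar h$, $h$ & mean height \eqref{eq:hbar} and position of the layer \eqref{eq:decomp}
\end{tabular}
\end{center}

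\section{Preliminaries}\label{sec:prelim}

Unless stated otherwise, we rescale so that $\eps=1$ and work in large cylinders $Q_R$. All solutions satisfy $|u|\le M$, so all their derivatives are bounded at distance at least $1/2$ from the parabolic boundary. Constants $C,c>0$ depend only on $n,\alpha,M,W$ and on the number of derivatives involved.

\subsection{Conservation laws and exponential decay}

The equation gives
\begin{equation}\label{eq:laws}
\partial_te=\dv(\nabla u^Tu_t)-|u_t|^2,\qquad \dv T=-\nabla u^Tu_t.
\end{equation}

\begin{lemma}[Exponential decay]\label{lem:exp}
Let $u$ be a solution in $Q_r(X)$, $r\ge2$. If $Q_r(X)$ misses $\cI$, then $|\partial^k(u-z)|(X)\le Ce^{-cr}$ for some $z\in Z$ and all $k\ge0$. In general, there is $c_0>0$ such that, with $K(X):=e^{-c_0|X|}\mathbf 1_{\{t>0\}}$,
\begin{equation}\label{eq:sqrte}
\sqrt{e(X)}\le C\iint_{Q_r(X)}K(X-X')^2\,W(u(X'))\,dX'+Ce^{-cr}.
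\end{equation}
\end{lemma}

\begin{proof}
In the first case, $u$ stays in one ball $B_\lambda(z)$, and $(\partial_t-\Delta)|u-z|^2\le-c|u-z|^2$. An exponential barrier and interior estimates give the claim.

In general, let $\rho\in[0,r-1]$ be maximal such that $Q_\rho(X)$ misses $\cI$. Then $\sqrt{e(X)}\le Ce^{-c\rho}$. If $\rho<r-1$, there is $X'\in\cI\cap\overline Q_\rho(X)$, and $W(u)\ge c$ in $Q_c(X')$. The integral in \eqref{eq:sqrte} is then at least $ce^{-4c_0\rho}$. It suffices to take $c_0$ small.
\end{proof}

\subsection{The calibration and the excess}

\begin{lemma}[Calibration]\label{lem:calib}
There is $\psi:\R^N\to[0,\sigma]$, $1$-Lipschitz for $d_W$, such that $\psi(a)=0$, $\psi(b)=\sigma$, and
\begin{equation}\label{eq:strict}
\psi(z')-\psi(z)<d_W(z,z')\quad\text{for distinct wells with }(z,z')\ne(a,b).
\end{equation}
\end{lemma}

\begin{proof}
Multiply the length element of $d_W$ by a continuous factor with values in $[\frac12,1]$, equal to $\frac12$ near $Z\setminus\{a,b\}$ and to $1$ outside small balls around these wells. Let $\tilde d$ be the resulting distance. By (W2), if the balls are small, every path from $a$ to $b$ that meets them has $\tilde d$-length greater than $\sigma$. Hence $\tilde d(a,b)=\sigma$. Also $\tilde d(z,z')<d_W(z,z')$ for distinct wells with $z\notin\{a,b\}$. Take $\psi:=\min\{\tilde d(a,\cdot),\sigma\}$.
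\end{proof}

At almost every point, $|\partial(\psi\circ u)|\le\sqrt{2W(u)}\,|\partial u|$ for all space-time directional derivatives $\partial$. Hence there is a measurable map $p$ with
\[
\partial(\psi\circ u)=p\cdot\partial u,\qquad |p|^2\le2W(u).
\]
In particular $|\nabla(\psi\circ u)|\le e$. For a unit vector $\nu$, define
\begin{equation}\label{eq:excess}
\fe_\nu:=e-\partial_\nu(\psi\circ u)\ge0,\qquad E(R,\nu):=R^{-n-1}\iint_{Q_R}\fe_\nu .
\end{equation}
The excess is invariant under parabolic rescaling. We omit $\nu$ when it is the direction of the $s$-axis. Expanding squares gives
\begin{equation}\label{eq:coerce}
|\nabla'u|^2+|u_s-p|^2\le2\fe,\qquad \fe_{\nu'}\le2\fe_\nu+|\nu-\nu'|^2e.
\end{equation}

\begin{lemma}[Local energy inequality]\label{lem:energy}
For $k\in(0,1)$,
\[
\sup_{-(kR)^2<t\le0}\int_{B_{kR}}\fe+\iint_{Q_{kR}}|u_t|^2\le C_kR^{-2}\iint_{Q_R}\fe .
\]
The same holds with $e$ in place of $\fe$.
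\end{lemma}

\begin{proof}
By \eqref{eq:laws},
\[
\partial_t\fe=-|u_t|^2+\dv_y(\nabla'u^Tu_t)+\partial_s\big((u_s-p)\cdot u_t\big).
\]
For a spatial cutoff $\varphi$, \eqref{eq:coerce} gives
\[
\frac{d}{dt}\int\varphi^2\fe\le-\frac12\int\varphi^2|u_t|^2+4\int|\nabla\varphi|^2\fe .
\]
Integrate from a suitable initial time in $(-R^2,-k^2R^2)$. For $e$, take $p=0$.
\end{proof}

\subsection{Minimal connections}

Reparametrizing paths shows that $\sigma$ is the infimum of $J$ among maps from $a$ to $b$. A minimal connection solves $q''=\nabla W(q)$, converges exponentially at $\pm\infty$, and satisfies
\begin{equation}\label{eq:equi}
(\psi\circ q)'=|q'|^2=2W(q)>0,\qquad \|q'\|^2=\sigma.
\end{equation}
The next lemma is standard (compare \cite{Sch02,Fus16}).

\begin{lemma}\label{lem:conn}
If $U_j$ goes from $a$ to $b$ and $J(U_j)\to\sigma$, then, after translations and along a subsequence, $\|U_j-q\|_{H^1}\to0$ for a minimal connection $q$. There are finitely many minimal connections up to translation, and
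\begin{equation}\label{eq:gap}
\ip{\cL w}{w}\ge c\|w\|_{H^1}^2\quad\text{whenever }\ip{w}{q'}=0.
\end{equation}
\end{lemma}

\begin{proof}
The maps $U_j$ are uniformly bounded by (W1), and stay away from $Z\setminus\{a,b\}$ by (W2). Translate so that $\psi(U_j(0))=\sigma/2$, and let $q$ be a weak $H^1_{\rm loc}$ limit. Then $J(q)\le\sigma$, so $q$ has limits in $\{a,b\}$ at $\pm\infty$. The total variation of $\psi\circ U_j$ tends to $\sigma$, so $\psi\circ q$ is nondecreasing. Thus $q$ is a minimal connection.

No energy is lost in the limit. Hence $U_j'\to q'$ in $L^2$, and the tails of $U_j$ have uniformly small energy. These tails stay near $a$ and $b$, where $W$ is comparable to the squared distance. This gives convergence in $H^1$.

The operator $\cL$ is nonnegative by minimality and has positive essential spectrum by (W1). So (W3) gives \eqref{eq:gap}. This in turn shows that minimal connections are isolated up to translation, and finiteness follows from compactness.
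\end{proof}

\section{The lower density estimate}\label{sec:density}

\subsection{The entropy inequality}

The trace of $T$ on any two-dimensional subspace is at least $2W(u)$. The next lemma exploits this by the entropy method of \cite{DGPR26}. We give a complete proof of the version that we need.

Let $G_\varsigma$ be the heat kernel of $\R^n$ at time $\varsigma$. Let $\mathcal C_\Lambda$ be the compact convex set of symmetric matrices $S$ with $|S|\le\Lambda$ whose two smallest eigenvalues satisfy $\lambda_1+\lambda_2\ge1/\Lambda$.

\begin{lemma}[Entropy inequality]\label{lem:entropy}
Let $\rho_0\ge0$ and $T_0$ be smooth and compactly supported, with $T_0\in\rho_0\,\mathcal C_\Lambda$ pointwise. Set
\[
m:=\int\rho_0>0,\qquad D:=\int_{\{\rho_0>0\}}\frac{|\dv T_0|^2}{\rho_0},\qquad \rho_\varsigma:=G_\varsigma*\rho_0.
\]
Then, for every $R\ge1$,
\[
\int\rho_1\log\rho_1\le m\log\frac{m}{R^{n-1}}+C(n,\Lambda)(m+R^2D).
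\]
\end{lemma}

\begin{proof}
Write $\rho=\rho_\varsigma$ and
\[
S:=\frac{G_\varsigma*T_0}{\rho}\in\mathcal C_\Lambda,\qquad F:=\frac{G_\varsigma*\dv T_0}{\rho},\qquad \ell:=\nabla\log\rho,\qquad \omega:=|\nabla S|+|F|.
\]
These functions and their derivatives grow at most polynomially, which justifies the integrations by parts below. The Cauchy--Schwarz inequality gives $\int\rho|F|^2\le D$. Moreover, $(\partial_\varsigma-\Delta)(\rho|S|^2)=-2\rho|\nabla S|^2$. Hence
\begin{equation}\label{eq:omega}
\int_1^{R^2}\!\!\int\rho\,\omega^2\,dx\,d\varsigma\le C(m+R^2D).
\end{equation}
From $\dv(\rho S)=\rho F$ we obtain $|S\ell|\le C\omega$.

Set $c_1:=1/(8\Lambda)$, so that $\lambda_2(S)\ge4c_1$. Where $\lambda_1(S)<3c_1$, the first eigenvalue is simple, with a unit eigenvector $\nu$, and the component of $\ell$ orthogonal to $\nu$ is $O(\omega)$. Where $\lambda_1(S)\ge c_1$, we have $|\ell|\le C\omega$.

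Let $\chi$ be a smooth function of $\lambda_1(S)$ with values in $[0,1]$, equal to $1$ for $\lambda_1\le c_1$ and to $0$ for $\lambda_1\ge2c_1$. Put $V:=\chi\nu$, which is locally defined up to sign. Since $\partial_VV=\chi^2\partial_\nu\nu+\chi(\partial_\nu\chi)\nu$ and $\partial_\nu\nu\perp\nu$, we have
\[
|\nabla V|\le C\omega,\qquad |\ell|^2\le(V\cdot\ell)^2+C\omega^2,\qquad |\ell\cdot\partial_VV|\le C\omega^2.
\]
The vector field in the following identity is even in $V$, hence globally defined:
\begin{align*}
&\rho^{-1}\dv\big(\rho\,[(V\cdot\ell)V+\partial_VV-(\dv V)V]\big)\\
&\qquad=(V\cdot\ell)^2+\nabla\ell(V,V)+2\ell\cdot\partial_VV+\operatorname{tr}\big((\nabla V)^2\big)-(\dv V)^2.
\end{align*}
The function $\log\rho+|x|^2/(4\varsigma)$ is convex, so $\nabla\ell\ge-I/(2\varsigma)$. Integrating the identity against $\rho$, we obtain
\[
-\frac{d}{d\varsigma}\int\rho\log\rho=\int\rho|\ell|^2\le\frac{m}{2\varsigma}+C\int\rho\,\omega^2.
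\]
Integrate over $[1,R^2]$, and use \eqref{eq:omega} and $\rho_{R^2}\le mR^{-n}$.
\end{proof}

\subsection{Clearing-out and flatness}

For $n=2$, estimates of the following kind are proved in \cite{Bet25,DFWW26}. No discrepancy bound is needed here.

\begin{proposition}[Lower density bound]\label{prop:density}
There is $\eta_0>0$ such that, if $u$ is a solution in $Q_R$ with $R\ge1$ and $0\in\cI$, then
\[
A(R):=R^{-n-1}\iint_{Q_R}e\ge\eta_0.
\]
\end{proposition}

\begin{proof}
\textit{Step 1. Decay of small energy.}
Let $R$ be large. Let $\eta$ be a spatial cutoff between $B_{3R/4}$ and $B_{7R/8}$, multiplied by $\mathbf 1_{\{t>-(7R/8)^2\}}$. Write $\overline F:=K*(\eta F)$ for the space-time convolution. We use \eqref{eq:sqrte}, the bound $e\le C\sqrt e$, the inequality $K*K^2\le CK$, and \eqref{eq:laws}. With $\varpi:=e^{-cR}$, they give, in $Q_{R/2}$,
\begin{gather*}
e\le C(\overline e+\varpi),\qquad \overline e\le C\big(\overline{W(u)}+\varpi\big),\\
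|\dv\overline T|^2\le C(\overline e+\varpi)\big(\overline{|u_t|^2}+\varpi\big).
\end{gather*}
Let $\varphi$ be a cutoff between $B_{R/4}$ and $B_{R/2}$. For each $t\in(-R^2/4,0]$, Lemma~\ref{lem:entropy} applies with a fixed $\Lambda$ to
\[
\rho_0:=\varphi^2(\overline e+\varpi),\qquad T_0:=\varphi^2(\overline T+\varpi I).
\]
Set $A':=A(R)+e^{-cR}$, with a smaller $c$. By Lemma~\ref{lem:energy},
\[
m(t)\le CA'R^{n-1},\qquad \int_{-R^2/4}^0(m+R^2D)\,dt\le CA'R^{n+1}.
\]

We bound the entropy from below by $\rho_1\log\rho_1\ge-\sqrt{\rho_1}$. Split the integral defining $\overline e$ over unit space-time cubes $\mathsf Q$. Subadditivity of the square root and \eqref{eq:sqrte} give
\[
\int_{-R^2/4}^0\int\sqrt{\rho_1}\le C\sum_{\mathsf Q}\sup_{\mathsf Q}\sqrt{\eta e}+Ce^{-cR}\le CA'R^{n+1}.
\]
Lemma~\ref{lem:energy} and Lemma~\ref{lem:entropy} thus yield
\[
\log\frac1{CA'}\int_{-R^2/4}^0m\,dt\le CA'R^{n+1}.
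\]
Since $\rho_0\ge c\varphi^2e$, there are $\eta_1>0$ and $R_0$ such that
\begin{equation}\label{eq:Adecay}
A(R/4)\le\tfrac12\big(A(R)+e^{-cR}\big)\quad\text{if }A(R)\le\eta_1\text{ and }R\ge R_0.
\end{equation}

\textit{Step 2. Iteration.}
Since $0\in\cI$, we have $A(r)\ge c_2r^{-n-1}$ for $1\le r\le R$. Increase $R_0$ and choose $\eta_0$ so that
\[
\eta_0+e^{-cR_0}<\min\{\eta_1,\,c_2(4R_0)^{-n-1}\}.
\]
If $A(R)<\eta_0$, then $R>4R_0$. By \eqref{eq:Adecay} and induction, $A(r)\le\eta_0+e^{-cr}$ for all $r=4^{-k}R\ge R_0$. This is a contradiction for $r\in[R_0,4R_0)$.
\end{proof}

We state the next lemma in the original variables.

\begin{lemma}[Flatness]\label{lem:flat}
Let $u_j$ solve \eqref{eq:AC} in $Q_1$, with $\eps_j\to0$ and $\iint_{Q_1}\fe\to0$. Along a subsequence, one of the following holds on compact subsets of $Q_1$.
\begin{itemize}
\item[(a)] The maps $u_j$ converge to a well, and the interfaces $\cI_j$ are eventually empty.
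\item[(b)] For some $s_1$, we have $u_j\to u_*(s-s_1)$ in $L^1$ and $e\,dx\,dt\rightharpoonup\sigma\mathcal H^{n-1}\llcorner\{s=s_1\}\,dt$. The sets $\cI_j$ accumulate only on $\{s=s_1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a cutoff $\varphi$,
\begin{equation}\label{eq:eparts}
\iint\varphi e=\iint\varphi\fe-\iint\psi(u_j)\,\partial_s\varphi ,
\end{equation}
so the energies are locally bounded. By \eqref{eq:coerce} and Lemma~\ref{lem:energy}, the functions $d_W(z,u_j)$, $z\in Z$, are locally bounded in $W^{1,1}$, and their derivatives in $y$ and $t$ tend to zero in $L^1_{\rm loc}$. Hence a subsequence of $u_j$ converges in $L^1$ to a $Z$-valued function $u_0(s)$.

By \eqref{eq:eparts}, the energies converge to $\partial_s\psi(u_0)$. Therefore $|\partial_sd_W(z,u_0)|\le\partial_s\psi(u_0)$ for all $z\in Z$. By \eqref{eq:strict}, $u_0$ can only jump from $a$ to $b$, so it jumps at most once. Finally, Proposition~\ref{prop:density} shows that every accumulation point of $\cI_j$ lies in the support of the limit energy.
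\end{proof}

\section{The excess estimate}\label{sec:excess}

\subsection{Slicing}\label{sec:slice}

Fix a small $\gamma>0$. Let $u$ be a solution in $Q_R$ with $0\in\cI$, and let $E(R)$ and $1/R$ be small depending on $\gamma$. By Lemma~\ref{lem:flat}, $\cI\cap Q_{3R/4}\subset\{|s|<\gamma R\}$, with the phase $a$ below and $b$ above. By Lemma~\ref{lem:exp}, $u-u_*$ and its derivatives are $O(e^{-c\gamma R})$ in $Q_{R/2}\cap\{|s|\ge2\gamma R\}$.

Set $r:=R/4$. Over $P_r$, we replace $u$ by a smooth interpolation which equals $u$ for $|s|\le r/2$ and $u_*$ for $|s|\ge r$, and we keep the name $u$. The equation then holds in $P_r\times\R$ up to an error $O(e^{-cR})$ in every $C^k$ norm, supported in $|s|\le r$. These exponential errors, even multiplied by powers of $R$, are absorbed by the terms $e^{-\sqrt R}$ below. We do not display them.

For $Y=(y,t)$, define
\[
f:=\int_\R\fe\,ds=\tfrac12\|\nabla'u\|^2+J(u(y,\cdot,t))-\sigma,\qquad
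\tau(Y):=\iint_{P_1(Y)}\big(f+\|u_t\|^2+e^{-\sqrt R}\big),
\]
and put $\mu:=R^{n+1}\big(E(R)+e^{-\sqrt R}\big)$. By Lemma~\ref{lem:energy},
\begin{equation}\label{eq:mu}
R^2\sup_t\int_{B_r}f+R^2\iint_{P_r}\|u_t\|^2+\iint_{P_{r-1}}\tau\le C\mu .
\end{equation}
The \textit{mean height} is
\begin{equation}\label{eq:hbar}
\bar h(Y):=\int_\R\Big(\mathbf 1_{\{s>0\}}-\frac{\psi(u)}{\sigma}\Big)\,ds,\qquad |\bar h|\le C\gamma R.
\end{equation}
We normalize each minimal connection by $\int s|q'|^2\,ds=0$. By \eqref{eq:equi}, the mean height of $q(s-h)$ is then $h$.

\begin{lemma}[Good slices]\label{lem:good}
There is $\tau_*>0$ such that, on the set $\{\tau<\tau_*\}\subset P_{r-1}$,
\begin{equation}\label{eq:decomp}
u(y,s,t)=U(Y,s-h(Y)),\qquad U=q+w,\qquad \ip{w}{q'}=0.
\end{equation}
Here $q$ is a locally constant minimal connection, and $h,w$ are smooth. If $\partial^k$ denotes derivatives in $(y,t)$, then, for all $k,l\ge0$,
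\begin{equation}\label{eq:linear}
|h-\bar h|+|\partial^{k+1}h|+\|\partial^kw\|_{H^l}\le C\sqrt\tau .
\end{equation}
Let $\mathcal K$ be the fundamental solution of $\Box+c$, with $c$ as in \eqref{eq:gap}. If $\tau<\tau_*$ in $P_\rho(Y)$, $\rho\ge1$, then
\begin{equation}\label{eq:quadratic}
|\partial^k\Box h(Y)|+\|\partial^kw(Y)\|_{H^l}\le C\Big(\tau(Y)+\mathcal K*(\tau\mathbf 1_{P_\rho(Y)})(Y)+e^{-c\rho}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The maps $\nabla'u$ and $u_t$ solve the linearized system, whose coefficients have bounded derivatives. Interior estimates on unit cubes, summed in $s$, give
\begin{equation}\label{eq:smoothing}
\|\partial^{k+1}u\|_{H^l}\le C\sqrt{\tau(Y)}\quad\text{in }P_{1/2}(Y).
\end{equation}
Some slice over $P_{1/2}(Y)$ has $f\le C\tau(Y)$. By Lemma~\ref{lem:conn} and \eqref{eq:smoothing}, the slice over $Y$ is close in $H^1$ to a translate of a unique $q$. The implicit function theorem gives \eqref{eq:decomp}.

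Let $\mathcal N(w):=\nabla W(q+w)-\nabla W(q)-\nabla^2W(q)w$. Then
\[
\cL w+\mathcal N(w)=-(\Box u)(\cdot+h).
\]
By \eqref{eq:gap} and \eqref{eq:smoothing}, $\|w\|_{H^l}\le C\sqrt\tau$. Differentiating \eqref{eq:decomp} and the orthogonality condition gives the bounds on the derivatives of $h$ and $w$. The bound on $h-\bar h$ follows from
\[
|\psi(U)-\psi(q)|(\zeta)\le C(e^{-c|\zeta|}+|w|)|w|.
\]
This proves \eqref{eq:linear}.

With primes denoting derivatives in $\zeta=s-h$, the equation becomes
\[
(\Box+\cL)w=(\Box h)q'+\mathcal Q,\qquad
\mathcal Q:=(\Box h)w'+|\nabla'h|^2U''-2\nabla'h\cdot\nabla'w'-\mathcal N(w).
\]
By \eqref{eq:linear}, $\|\partial^k\mathcal Q\|_{H^l}\le C\tau$. Pairing with $q'$ gives $\sigma\Box h=-\ip{\mathcal Q}{q'}$, which proves the bound on $\partial^k\Box h$. Since $\partial^kw\perp q'$, \eqref{eq:gap} gives
\[
(\Box+c)\|\partial^kw\|\le C\tau
\]
in the sense of distributions. Compare $\|\partial^kw\|$ in $P_\rho(Y)$ with $C\mathcal K*(\tau\mathbf 1_{P_\rho(Y)})$ plus an exponential barrier. This gives \eqref{eq:quadratic} for $l=0$ and all $k$. The cases $l>0$ follow by solving the equation for $w''$.
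\end{proof}

\subsection{The Caccioppoli inequality}

We need a quantitative form of Allard's strong constancy lemma \cite{All86}.

\begin{lemma}[Constancy]\label{lem:const}
Let $f\ge0$, $\mathcal G$ and $F$ be smooth in $B_{2\rho}\subset\R^{n-1}$, with $\nabla f=\dv\mathcal G-F$. If $\mathcal S\subset B_\rho$ and $|\mathcal S|\ge|B_\rho|/2$, then
\[
\int_{B_\rho}f\le C\int_{\mathcal S}f+C\int_{B_{2\rho}}\big(|\mathcal G|+\rho|F|\big).
\]
\end{lemma}

\begin{proof}
Take $\rho=1$ and let $\varkappa$ be the last integral. With a cutoff $\eta$ between $B_{3/2}$ and $B_2$, set
\[
f_1:=\Delta^{-1}\dv\big(\dv(\eta\mathcal G)-\eta F\big).
\]
By the Calder\'on--Zygmund weak $(1,1)$ estimate, $|f_1|\le C\varkappa$ in $B_1$ outside a set of measure $|B_1|/4$. The pairing of $f_1$ with any fixed test function is $O(\varkappa)$, and the same holds for $\nabla f$.

Since $f-f_1$ is harmonic in $B_{3/2}$, its oscillation in $B_{5/4}$ is therefore at most $C\varkappa$. Evaluating at a suitable point of $\mathcal S$ gives $f-f_1\le C\int_{\mathcal S}f+C\varkappa$ in $B_{5/4}$. Integrate against a cutoff between $B_1$ and $B_{5/4}$.
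\end{proof}

\begin{proposition}[Caccioppoli inequality]\label{prop:cacc}
Let $\vartheta:=1/32$. There are $\kappa,\delta_1>0$ such that, if $0\in\cI$, $\xi\le\kappa$ in $Q_R$, $R\ge1/\delta_1$ and $E(R)\le\delta_1$, then
\[
E(\vartheta R)\le\frac{\vartheta^2}{2}\big(E(R)+e^{-\sqrt R}\big)+CR^{-n-3}\min_{h_0\in\R}\iint_{P_{R/8}}|\bar h-h_0|^2.
\]
\end{proposition}

\begin{proof}
Let $h_0$ be the mean of $\bar h$ over $P_{r/2}=P_{R/8}$, and set
\[
\mathfrak h:=R^{-2}\iint_{P_{r/2}}|\bar h-h_0|^2,\qquad \mathfrak t:=\iint_{P_{r/4}}\|\nabla'u\|^2.
\]
Given $\eta>0$, we choose $\tau_0\in(0,\tau_*)$ small, then $L$ large, then $\kappa$ and $\gamma$ small, and finally $\delta_1$ small. The constants $C$ in this proof do not depend on these parameters.

\medskip
\noindent\textit{Step 1. Separating the slices.}
Let $D(Y)$ be the parabolic distance from $Y$ to $\{\tau\ge\tau_0\}$. Take a maximal disjoint family of cylinders $P_1(Y_i)$ with $\tau(Y_i)\ge\tau_0$. By \eqref{eq:mu}, it has at most $C\mu/\tau_0$ members. Hence
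\begin{equation}\label{eq:count}
|\{D<\rho\}|\le C\rho^{n+1}\mu/\tau_0\quad\text{for }\rho\ge1.
\end{equation}
Set $\chi:=\min\{1,(D/L-1)_+\}$. Then
\[
|\nabla'\chi|\le1/L,\qquad |\{\chi<1\}|\le\Lambda\mu,\qquad \Lambda:=CL^{n+1}/\tau_0\ge1.
\]
On $\{D\ge L\}$, let
\[
\fw:=\|w\|_{H^1}+\|\nabla'w\|+\|w_t\|.
\]
By \eqref{eq:linear}, $\fw+|\nabla'h|+|h_t|\le C\sqrt{\tau_0}$ there. Apply \eqref{eq:quadratic} with $\rho=\min\{D/2,r/4\}$ and integrate, using \eqref{eq:mu} and \eqref{eq:count}. If $L$ is large depending on $\tau_0$, we obtain
\begin{equation}\label{eq:L1}
\iint_{P_{r/2}\cap\{D\ge L\}}\fw\le C\mu+\frac{C\mu}{\tau_0}\sum_{k\ge L}k^{n+1}e^{-ck}\le C\mu .
\end{equation}
Thus the excess controls the \textit{first} power of $\fw$.

\medskip
\noindent\textit{Step 2. The inner variation.}
Let $\ell:=\sqrt L$. For each $q$, set
\[
\omega(\zeta):=\max\{-\ell,\min\{\zeta,\ell\}\}+c_q,
\]
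where $c_q=O(e^{-c\ell})$ is chosen so that $\ip{\omega q'}{q'}=0$. By the normalization of $q$,
\begin{equation}\label{eq:orth}
\ip{(\zeta-\omega)q'}{q'}=0,\qquad \|(\zeta-\omega)q'\|\le Ce^{-c\ell}.
\end{equation}
With $\zeta=s-h$, define
\[
\Xi:=s-h_0-\chi\,\omega(\zeta)=(1-\chi)(s-h_0)+\chi(h-h_0)+\chi(\zeta-\omega).
\]
This function is Lipschitz in space, and
\[
\partial_s\Xi=(1-\chi)+\chi\mathbf 1_{\{|\zeta|>\ell\}},\qquad \nabla'\Xi=\chi\omega'\nabla'h-\omega\nabla'\chi .
\]
The vertical component of the second identity in \eqref{eq:laws} reads
\begin{equation}\label{eq:vertical}
\partial_sT_{nn}-\dv_y(u_s\cdot\nabla'u)=-u_s\cdot u_t,\qquad T_{nn}=|\nabla'u|^2-\xi .
\end{equation}
Let $\varphi(y)$ be a cutoff between $B_{r/4}$ and $B_{r/2}$. Testing \eqref{eq:vertical} with $\varphi^2\Xi$ gives
\begin{equation}\label{eq:inner}
\begin{split}
&\iint_{P_{r/2}}\varphi^2\int_\R\big(T_{nn}\,\partial_s\Xi-(u_s\cdot\nabla'u)\cdot\nabla'\Xi\big)\,ds\\
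&\qquad=\iint_{P_{r/2}}\big(\varphi^2\ip{\Xi u_s}{u_t}+\nabla'\varphi^2\cdot\ip{\Xi u_s}{\nabla'u}\big).
\end{split}
\end{equation}

\medskip
\noindent\textit{Step 3. The left-hand side of \eqref{eq:inner}.}
We first treat the term with the factor $1-\chi$. This is the only use of the discrepancy bound. Since $\xi\le\min\{\kappa,e\}\le\sqrt{\kappa e}$, estimate \eqref{eq:sqrte} gives
\[
\int_\R\xi\,ds\le C\sqrt\kappa\,K_1*\big((\sigma+f)\mathbf 1_{P_r}\big),\qquad K_1:=\int_\R K^2\,ds\in L^1.
\]
Therefore
\[
\iint\varphi^2(1-\chi)\int_\R T_{nn}\,ds\ge\iint\varphi^2(1-\chi)\|\nabla'u\|^2-C\sqrt\kappa\,\Lambda\mu .
\]

The other terms are supported in $\{D\ge L\}$, where $u_s=U'$ and $\nabla'u=\nabla'w-U'\nabla'h$. We use $T_{nn}\ge W(U)-\frac12|U'|^2$, the identity $W(q)=\frac12|q'|^2$, and $\ip{\omega q'}{q'}=0$. They give
\begin{align*}
\int_{\{|\zeta|>\ell\}}T_{nn}\,ds&\ge-C(e^{-c\ell}+\sqrt{\tau_0})\,\fw,\\
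-\nabla'h\cdot\ip{\omega'u_s}{\nabla'u}&\ge\frac\sigma2|\nabla'h|^2-C\sqrt{\tau_0}\,\fw\ge\frac14\|\nabla'u\|^2-C\sqrt{\tau_0}\,\fw,\\
|\nabla'\chi|\,|\ip{\omega u_s}{\nabla'u}|&\le C\ell L^{-1}\fw .
\end{align*}
By \eqref{eq:L1}, the left-hand side of \eqref{eq:inner} is at least
\[
\tfrac14\mathfrak t-C\big(\sqrt{\tau_0}+L^{-1/2}+\sqrt\kappa\,\Lambda\big)\mu .
\]

\medskip
\noindent\textit{Step 4. The right-hand side of \eqref{eq:inner}.}
The exponential decay outside the thin slab gives
\[
\|(s-h_0)u_s\|\le C\gamma R\sqrt{1+f}.
\]
On $\{D\ge L\}$ it also gives $\|(\zeta-\omega)w'\|\le C\gamma R\sqrt\tau$. Let $\partial$ be $\partial_t$ or a horizontal derivative. By \eqref{eq:orth},
\[
|\ip{(\zeta-\omega)q'}{\partial u}|=|\ip{(\zeta-\omega)q'}{\partial w-w'\partial h}|\le Ce^{-c\ell}\fw .
\]
Consequently
\[
|\ip{\Xi u_s}{\partial u}|\le C\Big((1-\chi)\gamma R\sqrt{1+f}+|\bar h-h_0|+\gamma R\sqrt\tau\Big)\|\partial u\|+Ce^{-c\ell}\chi\fw .
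\]
By \eqref{eq:mu}, $\iint(\|u_t\|^2+R^{-2}\|\nabla'u\|^2)\le CR^{-2}\mu$. So the right-hand side of \eqref{eq:inner} is at most
\[
C\big(\gamma\sqrt\Lambda+e^{-c\ell}\big)\mu+C\sqrt{\mu\mathfrak h}.
\]
Choosing the parameters in the stated order, we obtain
\begin{equation}\label{eq:tilt}
\mathfrak t\le\eta\mu+C\sqrt{\mu\mathfrak h}.
\end{equation}

\medskip
\noindent\textit{Step 5. From tilt to excess.}
Integrating the horizontal components of $\dv T=-\nabla u^Tu_t$ in $s$ gives
\[
\nabla'f=\dv_y\mathcal G-\ip{\nabla'u}{u_t},\qquad \mathcal G_{ij}:=\ip{\partial_iu}{\partial_ju}.
\]
On $\{\chi=1\}$ we have
\[
f\le\tfrac12\|\nabla'u\|^2+C\|w\|_{H^1}^2\le\tfrac12\|\nabla'u\|^2+C\sqrt{\tau_0}\,\fw,
\]
since $q$ is a critical point of $J$. Apply Lemma~\ref{lem:const} with $\rho=r/8$ at each time for which $\{\chi=1\}$ covers half of $B_\rho$. The other times have total measure at most $C\Lambda\mu R^{1-n}$, and there we use \eqref{eq:mu}. Together with \eqref{eq:L1} and $\mathfrak t\le C\mu$, this gives
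\[
\iint_{P_{r/8}}f\le C\sqrt{\mu\mathfrak t}+C\big(\sqrt{\tau_0}+\Lambda\mu R^{-n-1}\big)\mu .
\]
The last bracket is at most $\eta$ for suitable parameters. By \eqref{eq:tilt} and Young's inequality,
\[
\iint_{P_{\vartheta R}}f\le C\sqrt\eta\,\mu+C_\eta\mathfrak h.
\]
It remains to fix $\eta$ small.
\end{proof}

\subsection{Decay of the excess}

\begin{proposition}[Excess decay]\label{prop:decay}
For each $\beta\in(0,1)$ there are $\theta\in(0,\frac12)$ and $\delta_2>0$ with the following property. Let $0\in\cI$, $\xi\le\kappa$ in $Q_R$, $R\ge1/\delta_2$ and $E(R,\nu)\le\delta_2$. Set $\mathbf E:=E(R,\nu)+e^{-\sqrt{\theta R}}$. Then there is a unit vector $\nu'$ with
\[
E(\theta R,\nu')\le\theta^{2\beta}\mathbf E,\qquad |\nu'-\nu|\le C\sqrt{\mathbf E}.
\]
\end{proposition}

\begin{proof}
Fix $\theta=\vartheta^k/2$, with $k\ge1$ to be chosen. The constants $C$ below do not depend on $k$. It suffices to consider a sequence of solutions with $R\to\infty$ and $\mathbf E\to0$, and to prove the conclusion along a subsequence. We omit the index. By Lemma~\ref{lem:flat}, we may let $\gamma\to0$, with $\gamma\ge R^{-1/4}$.

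\medskip
\noindent\textit{Step 1. The caloric limit.}
Choose any coordinates in which $E(R/2)\le C\mathbf E$, and apply Section~\ref{sec:slice} at the scale $R/2$. On $P_{1/8}$ set
\[
\hat h(y,t):=\frac{\bar h(Ry,R^2t)-h_1}{R\sqrt{\mathbf E}},
\]
where $h_1$ is a median of $\bar h$. Then $|\hat h|\le C\gamma/\sqrt{\mathbf E}$. In the rescaled variables, the functions
\[
F_1:=\frac{\|\nabla'u\|+R\|u_t\|}{\sqrt{\mathbf E}},\qquad F_2:=\sqrt{f/\mathbf E}
\]
are bounded in $L^2(P_{1/8})$. Since $\sigma\,\partial\bar h=-\ip{p}{\partial u}$ and $\|p\|^2\le2(\sigma+f)$,
\begin{equation}\label{eq:Dh}
|\nabla_{y,t}\hat h|\le CF_1+C\sqrt{\mathbf E}\,F_1F_2.
\end{equation}
Hence $\|\nabla_{y,t}(\hat h|\hat h|)\|_{L^1}\le C\|\hat h\|_{L^2}+C\gamma$. The function $\hat h|\hat h|$ has median zero, so the Poincar\'e inequality bounds it in $W^{1,1}$. A subsequence of $\hat h$ therefore converges strongly in $L^2$ to some $\hat h_\infty$. By \eqref{eq:Dh}, $\|\hat h_\infty\|_{H^1}\le C$.

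Integrating \eqref{eq:vertical} in $s$ gives $\ip{u_s}{u_t}=\dv_y\ip{u_s}{\nabla'u}$. Thus
\[
\sigma\,\Box\bar h=\ip{u_s-p}{u_t}-\dv_y\ip{u_s-p}{\nabla'u}.
\]
By \eqref{eq:coerce}, both inner products become $O(\sqrt{\mathbf E})$ in $L^1$ after rescaling and normalization. So $\hat h_\infty$ is caloric, and its derivatives are bounded by $C$ in $P_{1/16}$.

\medskip
\noindent\textit{Step 2. The new direction.}
Fix a smooth function $\Phi\ge0$, $\Phi\not\equiv0$, which is radial in $x$ and compactly supported in $Q_\theta$. The vector
\[
V:=R^{-n-1}\iint\Phi(x/R,t/R^2)\,\nabla(\psi\circ u)
\]
does not depend on the coordinates. In the coordinates of Step 1, the integral of $|\nabla'(\psi\circ u)|$ over $Q_{R/8}$ is at most $CR^{n+1}\sqrt{\mathbf E}$. Replacing $\Phi$ by its value on $\{s=0\}$ therefore changes the horizontal part $V'$ by $o(\sqrt{\mathbf E})$. Using also Lemma~\ref{lem:flat}, we obtain
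\begin{equation}\label{eq:V}
\frac{V'}{\sqrt{\mathbf E}}\to-\sigma\iint\Phi(y,0,t)\nabla'\hat h_\infty,\qquad V_n\to\sigma\iint\Phi(y,0,t)>0.
\end{equation}
Apply this with $\nu$ vertical, and set $\nu':=V/|V|$. Then eventually $|\nu'-\nu|\le C\sqrt{\mathbf E}$. By \eqref{eq:coerce} and \eqref{eq:eparts}, $E(R/2,\nu')\le C\mathbf E$.

\medskip
\noindent\textit{Step 3. Decay.}
Repeat Step 1 with $\nu'$ vertical. Now $V'=0$, so by \eqref{eq:V} a weighted mean of $\nabla'\hat h_\infty$ over $P_\theta$ vanishes. Hence the oscillation of $\hat h_\infty$ in $P_\rho$ is at most $C\rho^2$ for $\theta\le\rho\le1/16$.

Let $x_i:=\limsup E(\vartheta^iR/2,\nu')/\mathbf E$. For $0\le i<k$, Proposition~\ref{prop:cacc} eventually applies at the scale $\vartheta^iR/2$. The mean heights at these scales agree up to exponentially small errors, and $e^{-\sqrt{\vartheta^iR/2}}=o(\mathbf E)$. Therefore
\[
x_0\le C,\qquad x_{i+1}\le\frac{\vartheta^2}{2}x_i+C\vartheta^{2i}.
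\]
It follows that $x_k\le C\theta^2$. We choose $k$ so that $C\theta^2<\theta^{2\beta}$.
\end{proof}

\section{Second-order estimates}\label{sec:second}

\subsection{The estimates for the interface}

We orient graphs upward, so that
\[
v=\frac{\partial_tg}{\sqrt{1+|\nabla'g|^2}},\qquad H=-\dv_y\frac{\nabla'g}{\sqrt{1+|\nabla'g|^2}}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use \eqref{eq:eparts} with cutoffs increasing to $\mathbf 1_{B_1}$. By (ii), the excess in $Q_{15/16}$ tends to zero with $\delta_0$. By Lemma~\ref{lem:flat}, $\cI\cap Q_{7/8}$ lies in an arbitrarily thin slab around $\{s=0\}$, with $a$ below and $b$ above. We rescale to $\eps=1$ and $R=1/\eps$, and fix $\frac{1+\alpha}{2}<\beta<\beta'<1$.

\medskip
\noindent\textit{Step 1. Iteration to a logarithmic scale.}
Let $X\in\cI\cap Q_{3R/4}$. We iterate Proposition~\ref{prop:decay} at $X$ with the exponent $\beta'$, starting from the radius $R/8$. At the radii $R_k=\theta^kR/8\ge\log^3R$, the excess satisfies
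\[
E_k\le\theta^{2\beta'k}E_0+Ce^{-\sqrt{R_k}},
\]
so the iteration can be continued. The sum of the changes of direction is small with $\delta_0$.

We stop at the last such radius $\rho$, which is comparable to $\log^3R$, and call the corresponding direction $\nu_X$. Apply Section~\ref{sec:slice} in $Q_\rho(X)$, with origin $X$ and with $\nu_X$ vertical. Since $\beta<\beta'$, we have $\tau\le R^{-2\beta}$ everywhere. By Lemma~\ref{lem:good}, in $P_{\rho/8}$,
\begin{equation}\label{eq:first}
|\partial^{k+1}h|\le CR^{-\beta},\qquad |\partial^k\Box h|+\|\partial^kw\|_{H^l}\le CR^{-2\beta}.
\end{equation}
In particular, in $Q_{\rho/8}(X)$ the solution is $C^2$-close to a stationary one-dimensional minimal connection in the almost vertical direction $\nu_X$.

\medskip
\noindent\textit{Step 2. The interface is a graph.}
Every vertical line over $P_{2R/3}$ meets $\cI$. By Step 1, near each intersection point the solution passes upward from $a$ to $b$. Outside $\cI$ it cannot change wells. Hence each line contains exactly one such passage. The corresponding connection is locally constant in $(y,t)$, so it is a single connection $q$.

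Translate $q$ so that $\dist(q(0),Z)\ge2\lambda$. This changes $h$ only by a constant. By \eqref{eq:equi}, $q$ is an injective immersion. For a small fixed $\lambda'\le\lambda$, the set
\[
\Gamma:=\big\{|u-q(0)|<\lambda',\ (u-q(0))\cdot q'(0)=0\big\}\subset\cI
\]
is therefore a smooth graph $\{s=g(y,t)\}$ over $P_{2R/3}$, with $|\nabla'g|\le1/100$. The set $\cI$ lies within a bounded distance of it.

In the coordinates of Step 1, write $\Gamma$ as the graph of $\tilde g$. By the implicit function theorem,
\begin{equation}\label{eq:gh}
|\partial^k(\tilde g-h)|\le C\sum_{i\le k}\|\partial^iw\|_{H^{k+1}}.
\end{equation}
The quantity $v+H$ equals $\Box\tilde g$ up to terms cubic in the derivatives of $\tilde g$. By \eqref{eq:first} and \eqref{eq:gh}, $v+H$ and its first derivatives along $\Gamma$ are $O(R^{-2\beta})$.

\medskip
\noindent\textit{Step 3. The Schauder estimate.}
Return to the original variables. Use the derivative bound at distances below $\eps$ and the supremum bound at larger distances. This gives
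\[
\|v+H\|_{C^\alpha(P_{2/3})}\le C\eps^{2\beta-1-\alpha}\le C.
\]
The function $g$ has bounded gradient and solves the uniformly parabolic equation
\[
\partial_tg=\Big(\delta_{ij}-\frac{\partial_ig\,\partial_jg}{1+|\nabla'g|^2}\Big)\partial_{ij}g+\sqrt{1+|\nabla'g|^2}\,(v+H).
\]
The interior H\"older gradient estimate and the Schauder estimate \cite[Chapters XII and IV]{Lie96} give \eqref{eq:main1}. Since $\|g\|_{L^\infty}$ is small with $\delta_0$, interpolation shows that $\nabla'^2g$ is small too. Hence $d_\Gamma$ is bounded in $C^{2,\alpha}(Q_{11/20})$, and the nearest points on $\Gamma_t$ lie over $P_{3/5}$.

\medskip
\noindent\textit{Step 4. The rate for $v+H$.}
Set $\eps=1$ again, and let $X\in\Gamma$ lie over $P_{3R/5}$. The normal to $\Gamma$ at $X$ differs from $\nu_X$ by $O(R^{-\beta})$. Repeat the slicing with this normal as the vertical direction. By \eqref{eq:coerce}, the bounds \eqref{eq:first} persist up to powers of $\log R$. Since $2\beta>1$, the functions $w$ and $\tilde g-h$ and their derivatives are $O(1/R)$.

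Now $\nabla'\tilde g(0)=0$. By \eqref{eq:main1},
\[
|\nabla'\tilde g(Y)|+|\partial_t\tilde g(Y)|\le C(1+|Y|)/R.
\]
The same bound follows for $|\nabla'h|+|h_t|$, and then for $\|\nabla'u\|+\|u_t\|$. Since $f\le\frac12\|\nabla'u\|^2+C\|w\|_{H^1}^2$ and $e^{-\sqrt\rho}\le R^{-2}$, we obtain
\[
\tau(Y)\le C(1+|Y|)^2R^{-2}\quad\text{in }P_{\rho/10}.
\]
The kernel $\mathcal K$ has finite moments. So Lemma~\ref{lem:good} and \eqref{eq:gh} give, in $P_1$,
\begin{equation}\label{eq:second}
|\partial^{k+1}\tilde g|\le CR^{-1},\qquad |\partial^k\Box\tilde g|+|\tilde g-h|+\|w\|_{H^1}\le CR^{-2}.
\end{equation}
Thus $v+H$ and its first derivatives are $O(R^{-2})$. Rescaling as in Step 3 proves \eqref{eq:main2}.

\medskip
\noindent\textit{Step 5. The profile.}
On the normal line through $X$ we have $d_\Gamma=s$, and $\tilde g(0)=0$. By \eqref{eq:second}, the remainder $\mathcal R:=u-q(d_\Gamma)$ is $O(R^{-2})$ where $|d_\Gamma|\le\rho/10$. Elsewhere in $Q_{11R/20}$ it is $O(e^{-c\rho})$, by Lemma~\ref{lem:exp}. It solves
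\[
(\partial_t-\Delta)\mathcal R=-\big(\nabla W(u)-\nabla W(q(d_\Gamma))\big)-q'(d_\Gamma)\,(\partial_t-\Delta)d_\Gamma .
\]
If $k_i$ are the principal curvatures at the nearest point of $\Gamma_t$, then
\[
(\partial_t-\Delta)d_\Gamma=-(v+H)+d_\Gamma\sum_i\frac{k_i^2}{1+d_\Gamma k_i}.
\]
Since $q'$ decays exponentially, Steps 3 and 4 show that the last term in the equation for $\mathcal R$ is $O(R^{-2})$ in $C^\alpha$ of every unit cylinder. Interior estimates give $\|\mathcal R\|_{C^{2,\alpha}}\le CR^{-2}$ on unit cylinders centered in $Q_{R/2}$. Rescaling gives \eqref{eq:main3}.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:conn}, along a subsequence $u=q(d_j)+O(R_j^{-2})$ in $Q_{R_j/2}$, for a fixed $q$. Here $|\nabla d_j|=1$ and $|\nabla^2d_j|+|\partial_td_j|\le C/R_j$. If $d_j(0)$ were unbounded, $u$ would be a constant well, contradicting (ii). So a subsequence of $d_j$ converges to $x\cdot\nu+c$, and we absorb $c$ into $q$.
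\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:persist}]
Suppose that $\eps\xi\le\delta_0$ up to some time $t\ge t_0$. In each ball of the covering, Remark~\ref{rmk:nec} or Lemma~\ref{lem:exp} gives
\[
\eps\xi(\cdot,t)\le C(\eps/r)^2\le C\delta_0^2\le\delta_0/2.
\]
Since $|\partial_t(\eps\xi)|\le C\eps^{-2}$, the bound $\eps\xi\le\delta_0$ extends to the time $\min\{T,t+c\delta_0\eps^2\}$. We reach $T$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ae}]
Fix a pair $a,b$ and its calibration $\psi$. On $\Sigma_{ab}$, the density of $\nabla\psi(u_0)$ with respect to $\mu_0$ is the unit normal pointing from $a$ to $b$. The differentiation theorem for Radon measures holds for the centered cylinders
\[
C_r:=\overline B_r(x)\times[t-r^2,t+r^2].
\]
So, at $\mu_0$-almost every $X=(x,t)\in\Sigma_{ab}$, with normal $\nu$, the limit excess $\mathcal E:=\mu_0-\partial_\nu\psi(u_0)$ satisfies $\mathcal E(C_r)=o(\mu_0(C_r))$. By \eqref{eq:eparts},
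\[
\mu_0(C_{r/2})\le\mathcal E(C_r)+Cr^{n+1}.
\]
Iterating gives $\mu_0(C_r)=O(r^{n+1})$, and hence $\mathcal E(C_r)=o(r^{n+1})$.

We may assume that $X\in\operatorname{spt}\mu_0$. By Lemma~\ref{lem:exp}, $X$ is a limit of points of the diffuse interfaces. Apply Lemma~\ref{lem:flat} in $Q_r(x,t+r^2/100)$. For small $r$, and then all small $\eps$, it shows that (ii) holds in $Q_{r/2}(x,t+r^2/100)$ after rotation and rescaling. Theorem~\ref{thm:main} thus applies in a neighborhood of $X$.

By \eqref{eq:main1} and \eqref{eq:main3}, the graphs converge in $C^{2,\alpha'}$ to the interface of $u_0$. By \eqref{eq:main2}, the limit solves $v+H=0$, and it is therefore smooth.
\end{proof}

\end{document}
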